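\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\calD{\mathcal{D}}
\def\val{\mathrm{val}_p}
\def\Tr{\mathrm{Tr}}

\begin{document}

\title[Counterexamples to Helleseth's vanishing conjecture]
{Counterexamples to Helleseth's vanishing conjecture in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

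\begin{abstract}
Let $p$ be a prime and $q=p^n>2$. To an exponent $d$ and an element $a\in\FF_q$ one attaches the Weil sum $W_{q,d}(a)$ of the binomial $t^d-at$. Helleseth conjectured in the 1970s that $W_{q,d}(a)=0$ for some $a\neq0$, provided that $\gcd(d,q-1)=1$ and $d\equiv1\pmod{p-1}$. We disprove this conjecture for every $p$. It fails for a set of degrees $n$ of density one, and a positive proportion of all positive integers $d$ violate it over infinitely many fields of characteristic $p$. For these exponents we determine the exact $p$-adic valuation of $W_{q,d}(a)$ for all $a\neq0$.
\end{abstract}

\subjclass[2020]{11T23 (primary), 11T24, 11L05, 94A55 (secondary)}
\keywords{Weil sums of binomials, Helleseth's vanishing conjecture, Stickelberger's theorem, Gauss periods, cross-correlation of $m$-sequences}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

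We begin with the sums that appear in the conjecture. Let $p$ be a prime, let $q=p^n$, and let $\psi(t)=\zeta_p^{\Tr_{\FF_q/\FF_p}(t)}$, where $\zeta_p$ is a primitive $p$-th root of unity. For a positive integer $d$ and $a\in\FF_q$, the \emph{Weil sum} of $t^d-at$ is
\[
W_{q,d}(a):=\sum_{t\in\FF_q}\psi(t^d-at).
\]
Suppose that $\gcd(d,q-1)=1$. Then $W_{q,d}(0)=0$, and the numbers $W_{q,d}(a)-1$ with $a\neq0$ are the cross-correlation values of a maximal linear sequence of period $q-1$ and its decimation by $d$. If $d\equiv1\pmod{p-1}$, the substitutions $t\mapsto ct$ with $c\in\FF_p^\times$ show that $W_{q,d}(a)\in\ZZ$.

\begin{conjecture}[Helleseth \cite{He}]\label{conj}
If $q>2$, $\gcd(d,q-1)=1$ and $d\equiv1\pmod{p-1}$, then $W_{q,d}(a)=0$ for some $a\in\FF_q^\times$.
\end{conjecture}

This is known as the \emph{vanishing conjecture}. For $p=2$ it says that the cross-correlation of any two maximal linear sequences of the same period $2^n-1>1$ takes the value $-1$. We call $(q,d)$ a \emph{counterexample} if it satisfies the assumptions of Conjecture~\ref{conj} but not the conclusion. Our counterexamples depend on an auxiliary integer $r$.

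\begin{hypothesis}\label{hyp}
Put $H:=\max(p,3)$. We assume that
\[
r\geq400H^2\quad\text{and}\quad\gcd\big(r,(H-2)(p^r-1)\big)=1.
\]
By Fermat's little theorem, this holds whenever $r\geq400H^2$ is a power of a prime not dividing $(H-2)(p-1)$. In particular it holds for every prime $r\geq400H^2$.
\end{hypothesis}

\begin{notation}\label{not:main}
We put
\[
M:=p^r-1\quad\text{and}\quad\beta:=1+p+\dots+p^{H-3},
\]
so that $\beta=1$ for $p=2,3$. We fix an embedding $\overline\QQ\subset\overline\QQ_p$, normalize the valuation by $\val(p)=1$, and write $\omega$ for the Teichm\"uller character of $\FF_q^\times$. The \emph{Gauss period} of an $M$-th root of unity $\zeta$ is
\[
\eta(\zeta):=\zeta+\zeta^p+\dots+\zeta^{p^{r-1}}.
\]
\end{notation}

We prove the following two theorems.

\begin{theorem}\label{thm:field}
Assume Hypothesis~\ref{hyp}. Let $n\geq rp^r$ be a multiple of $r$, let $q=p^n$, and let
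\[
\calD:=\big\{1\leq d<q\;\big|\;\gcd(d,q-1)=1,\ d\equiv-\beta\pmod M\big\}.
\]
Then $\calD$ is nonempty, and its elements are congruent to $1$ modulo $p-1$. At least $7/8$ of them satisfy
\begin{equation}\label{eq:val}
\val\big(W_{q,d}(a)\big)=\frac{(H-1)n}{(p-1)r}+\val\Big(\eta\big(\omega(-a)^{\beta(q-1)/M}\big)\Big)<\infty
\end{equation}
for every $a\in\FF_q^\times$. In particular, Conjecture~\ref{conj} is false for $\FF_q$.
\end{theorem}

\begin{theorem}\label{thm:exponent}
Let $p$ be any prime. The positive integers $d$ such that $(p^n,d)$ is a counterexample for infinitely many $n$ form a set of positive lower density.
\end{theorem}

Thus the conjecture cannot be rescued by taking $q$ large in terms of $d$. Varying $r$ in Theorem~\ref{thm:field} gives the following.

\begin{corollary}\label{cor:density}
For every prime $p$, the set of $n$ such that Conjecture~\ref{conj} is false for $\FF_{p^n}$ has natural density one. For $p=2$ it contains all sufficiently large powers of any given prime.
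\end{corollary}

\begin{remark}\hfill
\begin{itemize}
\item Since $H-1\geq p-1$, formula \eqref{eq:val} gives $|W_{q,d}(a)|\geq q^{1/r}$ for all $a\neq0$.
\item The exponents are obtained by counting, and the fields are very large. For $p=2$ one may take $r=2^{12}$ and $n=2^{4108}$. We have not optimized the constants, and we prove nothing about fields of prime degree.
\end{itemize}
\end{remark}

The survey \cite{Ka19} describes the history of Conjecture~\ref{conj} and its role in sequence design and coding theory. To our knowledge the conjecture has been open in every characteristic. The closest earlier results are these.
\begin{itemize}
\item For $d=q-2$ and $p=2,3$ it asserts the existence of Kloosterman zeros. This follows from the work of Lachaud--Wolfmann \cite{LW} and Katz--Livn\'e \cite{KL}.
\item D.~Katz \cite{Ka12} proved it when $W_{q,d}$ takes exactly three values on $\FF_q^\times$.
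\item Nguyen \cite{Ng} proved it for Niho exponents.
\item Aubry and Langevin \cite{AL} proved the weaker statement that $3$ divides $W_{q,d}(a)$ for some $a\neq0$.
\item Aubry--Katz--Langevin \cite{AKL} and Katz--Langevin--Lee--Sapozhnikov \cite{KLLS} studied $\min_a\val(W_{q,d}(a))$ by means of Stickelberger's theorem. We start from the same expansion in Gauss sums, but we must bound the maximum over $a\neq0$.
\item Wan \cite{Wan} recently proved nonvanishing theorems for exponential sums of polynomials whose degree is small compared with $p$, in part by isolating a leading $p$-adic term.
\end{itemize}

Our contribution is to choose $d$ so that the leading terms come from a subfield of bounded size, and so that all the other terms are much smaller. The proof has four steps.

\medskip
Step 1: We write $(q-1)W_{q,d}(a)$ as a sum of products of two Gauss sums, indexed by the fractions $x$ with denominator $q-1$. The valuation of a term is given by the base-$p$ digit sums of $x$ and $-dx$. This is recalled in \S\ref{sec:stick}.

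Step 2: When $d\equiv-\beta\pmod M$, exactly $r$ terms have the least valuation among those with $Mx=0$. Their sum is a fixed number times a Gauss period. This period is nonzero, and its valuation is bounded independently of $n$ and $a$. So \eqref{eq:val} holds once the terms with $Mx\neq0$ have large enough valuation. This is Proposition~\ref{prop:criterion}.

Step 3: A term with $Mx\neq0$ can interfere only if both $x$ and $-dx$ have sparse expansions. In \S\ref{sec:generic} we deduce the main theorems from two propositions which say that most $d$ admit no such $x$. The count is in the spirit of the Gilbert--Varshamov argument for double circulant codes \cite{CPW}.

Step 4: We prove these propositions in \S\ref{sec:sparse}. The point is that a sparse expansion which does not have period $r$ forces $Mx$ to have a very large denominator, while there are few sparse expansions.

\section{Stickelberger's theorem}\label{sec:stick}

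In this section we express $W_{q,d}(a)$ through Gauss sums and record their valuations.

\subsection{Digit sums}

\begin{notation}
For $\xi\in\RR/\ZZ$, let $\langle\xi\rangle$ be its representative in $[0,1)$, and let $\|\xi\|$ be its distance to $0$. The \emph{digits} of $\xi$ are the integers $\xi_i:=\lfloor p\langle p^{i-1}\xi\rangle\rfloor$ for $i\geq1$. Thus $\langle\xi\rangle=\sum_{i\geq1}\xi_ip^{-i}$ and $(p^k\xi)_i=\xi_{i+k}$. When an exponent $d$ is given, we put
\[
\sigma_l(\xi):=\xi_1+\dots+\xi_l\quad\text{and}\quad w_l(\xi):=\sigma_l(\xi)+\sigma_l(-d\xi).
\]
Let $\TT\subset\RR/\ZZ$ be the group of elements of finite order prime to $p$, and let
\[
\TT_n:=\{x\in\TT\;|\;(p^n-1)x=0\}.
\]
\end{notation}

If $x=j/(p^n-1)$ with $0\leq j<p^n-1$, then the digits of $x$ have period $n$, and $\sigma_n(x)$ is the base-$p$ digit sum of $j$. Hence
\begin{equation}\label{eq:average}
\sum_{k=0}^{n-1}w_l(p^kx)=l\,w_n(x)\quad\text{for }x\in\TT_n\text{ and }l\geq1.
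\end{equation}

\begin{lemma}\label{lem:digits}\hfill
\begin{enumerate}
\item Two elements of $\TT$ of order at most $p^l$ with the same first $2l$ digits are equal.
\item If $z\in\TT$ has order $m$ and $\|\xi-z\|<p^{-l}/m$, then $\sigma_l(\xi)\geq\sigma_l(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Their representatives differ by less than $p^{-2l}$. Distinct fractions with denominators at most $p^l$ differ by at least $p^{-2l}$.

(2) This is clear if $z=0$. Otherwise $p^lz$ has order $m>1$, so $z$ is at distance at least $p^{-l}/m$ from $p^{-l}\ZZ/\ZZ$. Therefore $\xi$ and $z$ have the same first $l$ digits.
\end{proof}

\subsection{Gauss sums}

For $x\in\TT_n$ we write $\omega^x:=\omega^{(q-1)\langle x\rangle}$ and
\[
g(x):=-\sum_{t\in\FF_q^\times}\omega^{-x}(t)\psi(t).
\]
We have $g(0)=1$, and $g(px)=g(x)$ because $\psi(t^p)=\psi(t)$.

\begin{theorem}[Stickelberger]\label{thm:stick}
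For every $x\in\TT_n$ we have $\val(g(x))=\sigma_n(x)/(p-1)$.
\end{theorem}

\begin{proof}
See \cite[Proposition~6.13]{Wa}.
\end{proof}

\begin{lemma}\label{lem:expansion}
For every positive integer $d$ and every $a\in\FF_q^\times$,
\begin{equation}\label{eq:expansion}
(q-1)W_{q,d}(a)=q+\sum_{0\neq x\in\TT_n}g(x)\,g(-dx)\,\omega^{-dx}(-a).
\end{equation}
The term indexed by $x$ has valuation $w_n(x)/(p-1)$.
\end{lemma}

\begin{proof}
Fourier inversion gives $\psi(t)=-\frac1{q-1}\sum_{x\in\TT_n}g(x)\omega^x(t)$ for $t\neq0$. Hence
\[
W_{q,d}(a)=1+\frac1{(q-1)^2}\sum_{x,y\in\TT_n}g(x)g(y)\,\omega^y(-a)\sum_{t\in\FF_q^\times}\omega^{dx+y}(t).
\]
The inner sum is $q-1$ if $y=-dx$, and $0$ otherwise. Separating $x=0$ gives \eqref{eq:expansion}. The last assertion follows from Theorem~\ref{thm:stick}.
\end{proof}

\section{The leading term}\label{sec:leading}

From now on we assume Hypothesis~\ref{hyp}, and $d$ denotes a positive integer with
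\[
d\equiv-\beta\pmod M.
\]
The hypothesis implies
\begin{equation}\label{eq:size}
r\geq30H^2\log_p(2r).
\end{equation}
Indeed, $r/\log(2r)$ increases with $r$, and $\log_p(800H^2)\leq\log_27200<13$.

\begin{lemma}\label{lem:congruence}
We have $d\equiv1\pmod{p-1}$ and $\gcd(d,M)=\gcd(\beta,M)=1$.
\end{lemma}

\begin{proof}
This is clear for $p=2$. For odd $p$ we have $\beta\equiv p-2\equiv-1\pmod{p-1}$, which gives the congruence. Moreover $\gcd(\beta,M)$ divides $\gcd(p^{H-2}-1,p^r-1)=p-1$, so it equals $1$.
\end{proof}

We first compare the terms of \eqref{eq:expansion} that come from the subfield $\FF_{p^r}$. Put
\[
\Omega:=\{p^i/M\;|\;0\leq i<r\}\subset\TT_r.
\]

\begin{lemma}\label{lem:subfield}
Let $0\neq x\in\TT_r$. Then $w_r(x)=H-1$ if $x\in\Omega$, and $w_r(x)\geq H$ otherwise.
\end{lemma}

\begin{proof}
We have $-dx=\beta x$, which is nonzero by Lemma~\ref{lem:congruence}. Put $s=\sigma_r(x)$. Then $s=1$ exactly when $x\in\Omega$, and in that case $\sigma_r(\beta x)=H-2$. If $s\geq H-1$, then $w_r(x)\geq s+1\geq H$.

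It remains to treat $2\leq s\leq H-2$, where necessarily $H=p$. Write $x=j/M$ with $0<j<M$, and index the base-$p$ digits $j_i$ of $j$ by $\ZZ/r\ZZ$. Then
\[
\beta j\equiv\sum_{i=0}^{r-1}\big(j_i+j_{i-1}+\dots+j_{i-(p-3)}\big)p^i\pmod M.
\]
Every coefficient is at most $s\leq p-2$, so there are no carries. Therefore $\sigma_r(\beta x)=(p-2)s$ and $w_r(x)=(p-1)s\geq p$.
\end{proof}

The nonvanishing in the next lemma is a case of the results of Evans \cite{Ev} and Diamond--Gerth--Vaaler \cite{DGV}. We include a proof.

\begin{lemma}\label{lem:period}
For every $M$-th root of unity $\zeta$ we have $\eta(\zeta)\neq0$ and
\[
\val(\eta(\zeta))<\frac{p^r}{p-1}.
\]
\end{lemma}

\begin{proof}
Let $e=\prod_\ell\ell^{s_\ell}$ be the order of $\zeta$. For each prime $\ell\mid e$ choose a character $\chi_\ell$ of $(\ZZ/\ell^{s_\ell}\ZZ)^\times$ which is trivial if $s_\ell=1$, and primitive of $\ell$-power order if $s_\ell\geq2$. Let $\chi=\prod_\ell\chi_\ell$. By the Chinese remainder theorem,
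\[
\tau:=\sum_{u\in(\ZZ/e\ZZ)^\times}\chi(u)\zeta^u
\]
is a product of Gauss sums of the $\chi_\ell$. Each of these equals $-1$ or has absolute value $\ell^{s_\ell/2}$, so $\tau\neq0$.

We have $\chi(p)^r=1$, and the order of $\chi$ is prime to $r$ because $\gcd(r,M)=1$. Hence $\chi(p)=1$, and $\sum_u\chi(u)\eta(\zeta^u)=r\tau\neq0$. The numbers $\eta(\zeta^u)$ are Galois conjugates of $\eta(\zeta)$, so $\eta(\zeta)\neq0$.

The product of $\eta(\zeta^u)$ over $u\in(\ZZ/M\ZZ)^\times$ is therefore a nonzero integer of absolute value at most $r^M$. Its factors are algebraic integers, and the $r$ factors with $u=p^i$ equal $\eta(\zeta)$. Thus $r\,\val(\eta(\zeta))\leq M\log_pr$. Finally $(p-1)\log_pr<r$ by \eqref{eq:size}.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $n\geq rp^r$ be a multiple of $r$. Suppose that
\begin{equation}\label{eq:gap}
w_n(x)\geq\frac{(H-1)n}{r}+p^r\quad\text{for every }x\in\TT_n\setminus\TT_r.
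\end{equation}
Then \eqref{eq:val} holds for every $a\in\FF_q^\times$.
\end{proposition}

\begin{proof}
Put $\lambda=\frac{(H-1)n}{(p-1)r}$ and $\zeta=\omega(-a)^{\beta(q-1)/M}$. Since $g(px)=g(x)$, the terms of \eqref{eq:expansion} with $x\in\Omega$ add up to
\[
g(1/M)\,g(\beta/M)\,\eta(\zeta).
\]
For $x\in\TT_r$ we have $w_n(x)=\frac nrw_r(x)$. By Lemmas~\ref{lem:subfield} and~\ref{lem:period}, the displayed number has valuation
\[
\lambda+\val(\eta(\zeta))<\lambda+\frac{p^r}{p-1}.
\]

Every other term on the right of \eqref{eq:expansion} has valuation at least $\lambda+\frac{p^r}{p-1}$. For $x\notin\TT_r$ this is \eqref{eq:gap}. The term $q$ and the terms with $x\in\TT_r\setminus\Omega$ have valuation at least $\frac{Hn}{(p-1)r}$, which suffices because $n/r\geq p^r$. As $q-1$ is a $p$-adic unit, \eqref{eq:val} follows.
\end{proof}

\section{Generic exponents}\label{sec:generic}

In this section we reduce the main theorems to two statements about digits.

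\begin{definition}\label{def:light}
For $x\in\TT\setminus\TT_r$, let $m(x)>1$ be the order of $Mx$. The \emph{level} of $x$ is the integer $t\geq2$ such that
\[
p^{(t-2)r}<m(x)\leq p^{(t-1)r}.
\]
Let $B\geq3$ be an integer. A pair $(x,y)$, with $x$ of level $t$ and $y\in\ZZ x$, is \emph{$B$-light} if
\[
\sigma_{2tr}(x)+\sigma_{2tr}(y)<2tB.
\]
The exponent $d$ \emph{avoids} this pair if $y\neq-dx$.
\end{definition}

Multiplication by $p$ changes neither $m(x)$ nor the level.

\begin{proposition}\label{prop:light}
Suppose that $r\geq30B^2\log_p(2r)$. Then every $B$-light pair $(x,y)$ has $m(x)>6$, and
\[
\sum_{(x,y)\ B\text{-light}}m(x)^{-1/2}\leq\frac18.
\]
\end{proposition}

\begin{proposition}\label{prop:fixed}
Suppose that $r\geq30(17H)^2\log_p(2r)$, and let $L\geq rp^r$ be a multiple of $r$. Then at least half of the exponents
\[
d=Mu-\beta,\qquad1\leq u\leq p^{2L},
\]
satisfy \eqref{eq:gap} for all multiples $n\geq12L$ of $r$ simultaneously.
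\end{proposition}

Both propositions are proved in \S\ref{sec:sparse}.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:field}}]
By Lemma~\ref{lem:congruence}, the set $\calD$ is a fiber of the surjection $(\ZZ/(q-1)\ZZ)^\times\to(\ZZ/M\ZZ)^\times$. It has $\varphi(q-1)/\varphi(M)$ elements, all congruent to $1$ modulo $p-1$. By \eqref{eq:size}, Proposition~\ref{prop:light} applies with $B=H$.

Let $(x,y)$ be an $H$-light pair with $x\in\TT_n$, and put $m=m(x)$. The least common multiple of $M$ and the order of $x$ is $Mm$, and it divides $q-1$. The conditions $d\equiv-\beta\pmod M$ and $-dx=y$ allow at most one class modulo $Mm$. So the proportion of $d\in\calD$ which fail to avoid $(x,y)$ is at most
\[
\frac{\varphi(M)}{\varphi(Mm)}\leq\frac1{\varphi(m)}\leq m^{-1/2},
\]
where we use $\varphi(m)\geq\sqrt m$ for $m>6$. By Proposition~\ref{prop:light}, at least $7/8$ of the elements of $\calD$ avoid all these pairs.

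Fix such a $d$, and let $x\in\TT_n\setminus\TT_r$ have level $t$. None of the pairs $(p^kx,-dp^kx)$ is $H$-light, so $w_{2tr}(p^kx)\geq2tH$ for all $k$. Then \eqref{eq:average} gives
\[
w_n(x)\geq\frac{Hn}r\geq\frac{(H-1)n}r+p^r.
\]
Now apply Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:exponent}}]
Fix a prime $r$ large enough for Hypothesis~\ref{hyp} and Proposition~\ref{prop:fixed}. Let $d$ be one of the exponents provided by that proposition for some $L$. By Proposition~\ref{prop:criterion}, the sum $W_{p^n,d}$ has no zero on $\FF_{p^n}^\times$ whenever $r\mid n$ and $n\geq12L$.

Take $n=rk$ with $k>\max(d,12L)$ a prime. If a prime $\ell$ divides both $d$ and $p^n-1$, then the order of $p$ modulo $\ell$ divides $rk$ and is less than $k$. So it divides $r$, and $\ell\mid M$. This contradicts Lemma~\ref{lem:congruence}. Hence $\gcd(d,p^n-1)=1$, and $(p^n,d)$ is a counterexample for all these $n$.

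For every large $X$ there is a multiple $L\geq rp^r$ of $r$ with $p^{2L+r}\leq X<p^{2L+3r}$. We have found at least $p^{2L}/2\geq X/(2p^{3r})$ suitable exponents $d\leq X$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:density}}]
By Theorem~\ref{thm:field}, the set in question contains all large multiples of each prime $r\geq400H^2$. For every $R$, its complement therefore has upper density at most $\prod(1-1/r)$, taken over the primes $r\in[400H^2,R]$. This product tends to $0$ as $R\to\infty$. For $p=2$, every prime power $r\geq3600$ satisfies Hypothesis~\ref{hyp}, which gives the second assertion.
\end{proof}

\section{Scarcity of sparse expansions}\label{sec:sparse}

We use the following count twice. For positive integers $K$ and $U$, the number of strings of $K$ digits with sum at most $U$ is at most
\begin{equation}\label{eq:strings}
\binom{K+U}{U}\leq\big(\mathrm e\,(1+K/U)\big)^U.
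\end{equation}
If $K/U\leq2r/3$, this is at most $(2r)^U$, because $r\geq15$.

\subsection{Proof of Proposition~\ref{prop:fixed} assuming Proposition~\ref{prop:light}}

Here $d$ is fixed and $n$ is unbounded, so we examine the digits in windows of a fixed length. Put
\[
B:=17H,\qquad N:=12L,\qquad U:=\frac{2HN}r=\frac{24HL}r.
\]
All the exponents in Proposition~\ref{prop:fixed} satisfy $0<d<p^{2L+r}\leq p^{3L}$.

\begin{definition}
An element $\xi\in\TT$ is \emph{sparse} for $d$ if $w_N(\xi)\leq U$.
\end{definition}

\begin{lemma}\label{lem:choice}
At least half of the exponents $d=Mu-\beta$ with $1\leq u\leq p^{2L}$ have both of the following properties.
\begin{enumerate}
\item The exponent $d$ avoids every $B$-light pair $(x,y)$ with $m(x)\leq p^L$.
\item For every $\xi$ which is sparse for $d$, there are $\rho\in\QQ/\ZZ$ and an integer $1\leq v\leq p^L$ such that $vM\rho=0$ and $\|\xi-\rho\|\leq3p^{-9L}$.
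\end{enumerate}
\end{lemma}

\begin{proof}
(1) The equation $y=-dx$ reads $uMx=\beta x-y$, so it allows at most one class of $u$ modulo $m(x)$. For $6<m(x)\leq p^L$, such a class contains a proportion at most $2/m(x)\leq m(x)^{-1/2}$ of the values of $u$. By Proposition~\ref{prop:light}, property (1) fails for a proportion at most $1/8$.

(2) Suppose that $\xi$ is sparse for $d$ and has no approximation as in (2). Let $\xi'$ and $\xi''$ be the truncations of $\langle\xi\rangle$ and $\langle-d\xi\rangle$ after $N$ digits. Then
\begin{equation}\label{eq:near}
\|d\xi'+\xi''\|\leq p^{-9L},
\end{equation}
since $(d+1)p^{-N}\leq p^{-9L}$. Moreover,
\begin{equation}\label{eq:minor}
\|vM\xi'\|>2p^{-9L}\quad\text{for all }1\leq v\leq p^L.
\end{equation}
Otherwise $\xi'$ would be within $2p^{-9L}$ of a fraction with denominator $vM$, and this fraction would serve as $\rho$.

Now fix a pair $(\xi',\xi'')$ satisfying \eqref{eq:minor}. If \eqref{eq:near} holds for two values $u\neq u'$, then $\|(u-u')M\xi'\|\leq2p^{-9L}$, so $|u-u'|>p^L$. Thus the pair accounts for at most $p^L$ values of $u$. The $2N$ digits of $\xi'$ and $\xi''$ have sum at most $U$, and $2N/U=r/H$. By \eqref{eq:strings} and the assumption on $r$, the number of pairs is at most
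\[
(2r)^U\leq p^{24HL/(30B^2)}\leq p^{L/2}.
\]
So property (2) fails for a proportion at most $p^{-L/2}\leq1/8$.
\end{proof}

For the rest of this subsection we fix an exponent $d$ with these two properties.

\begin{lemma}\label{lem:window}
If $\xi\neq0$ is sparse for $d$, then
\[
\|Mp^L\xi\|<\frac1{2p}\quad\text{and}\quad w_r(p^L\xi)\geq H-1.
\]
\end{lemma}

\begin{proof}
Take $\rho$ and $v$ from Lemma~\ref{lem:choice}(2), and put $z=p^L\rho$. The $p$-part of $v$ divides $p^L$, so $z\in\TT$. The orders of $z$ and $-dz$ are at most $vM\leq p^{2L}$. We can write $p^L\xi=z+\epsilon$ with a real number $\epsilon$ such that
\[
|\epsilon|\leq3p^{-8L},\quad\text{and hence}\quad|d\epsilon|<p^{-5L}.
\]
Lemma~\ref{lem:digits}(2), applied to $z$ and to $-dz$, gives
\begin{equation}\label{eq:compare}
w_l(p^L\xi)\geq w_l(z)\quad\text{for all }l\leq3L.
\end{equation}

We claim that $z\in\TT_r$. If not, then $m(z)\leq v\leq p^L$, so the level $t$ of $z$ satisfies $2tr<2L+4r\leq3L$. By Lemma~\ref{lem:choice}(1) we have $w_{2tr}(p^kz)\geq2tB$ for all $k$. The first $3L$ positions contain $\lfloor3L/(2tr)\rfloor\geq3L/(4tr)$ disjoint blocks of length $2tr$. Therefore
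\[
w_N(\xi)\geq w_{3L}(p^L\xi)\geq w_{3L}(z)\geq\frac{3BL}{2r}>U,
\]
a contradiction. So $Mz=0$, and $\|Mp^L\xi\|\leq M|\epsilon|<1/(2p)$.

If $z\neq0$, the second assertion follows from \eqref{eq:compare} and Lemma~\ref{lem:subfield}. If $z=0$, then $\epsilon\neq0$, because $\xi$ is nonzero and has order prime to $p$. As $d>0$, one of $\epsilon$ and $-d\epsilon$ lies in $(-p^{-5L},0)$. Its first $r$ digits all equal $p-1$, so $w_r(p^L\xi)\geq r(p-1)\geq H-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
Let $n\geq N$ be a multiple of $r$, and let $x\in\TT_n\setminus\TT_r$. Give the position $i\in\ZZ/n\ZZ$ the weight $x_i+(-dx)_i$. The total weight is $w_n(x)$, and the window $I_k:=\{k+1,\dots,k+N\}$ has weight $w_N(p^kx)$. Let $S\subseteq\ZZ/n\ZZ$ be the set of $k$ such that $p^kx$ is not sparse for $d$.

The set $S$ is nonempty. Otherwise Lemma~\ref{lem:window} gives $\|p^kMx\|<1/(2p)$ for all $k$. Then $\|p^{k+1}Mx\|=p\|p^kMx\|$ for all $k$, which forces $Mx=0$.

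Choose a maximal subset $S'\subseteq S$ whose elements are at cyclic distance at least $N$ from one another, and put $\kappa=\#S'\geq1$. The windows $I_k$ with $k\in S'$ are disjoint, so their union $I$ has weight at least $\kappa U$.

At least $n-2N\kappa$ positions $k$ are at cyclic distance at least $N$ from $S'$. By maximality, such a $k$ is not in $S$. By Lemma~\ref{lem:window}, the block $\{k+L+1,\dots,k+L+r\}$ then has weight at least $H-1$. This block lies in $I_k$, which is disjoint from $I$. Each position lies in at most $r$ of these blocks, so the complement of $I$ has weight at least $(H-1)(n-2N\kappa)/r$. Altogether,
\[
w_n(x)\geq\frac{2HN\kappa+(H-1)(n-2N\kappa)}r=\frac{(H-1)n}r+\frac{2N\kappa}r.
\]
Since $2N\kappa/r\geq L/r\geq p^r$, this proves \eqref{eq:gap}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:light}}

\begin{lemma}\label{lem:count}
There are at most $(2r)^{2tB}$ $B$-light pairs $(x,y)$ with $x$ of level $t$.
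\end{lemma}

\begin{proof}
Both $x$ and $y$ have order at most $M\,m(x)\leq p^{tr}$. By Lemma~\ref{lem:digits}(1), each is determined by its first $2tr$ digits. Apply \eqref{eq:strings} to strings of $4tr$ digits with sum at most $2tB$.
\end{proof}

At level $2$ the definition gives no useful lower bound for $m(x)$. The next lemma supplies one.

\begin{lemma}\label{lem:repulsion}
If $(x,y)$ is $B$-light and $x$ has level $2$, then $m(x)>p^{\frac{3r}{8B}-1}$.
\end{lemma}

\begin{proof}
At most $4B-1$ of the first $4r$ digits of $x$ are nonzero. So at most $8B-2$ indices $1\leq i\leq3r$ satisfy $x_i\neq0$ or $x_{i+r}\neq0$. The remaining indices contain a run $k+1,\dots,k+l$ with
\[
l\geq\frac{3r-(8B-2)}{8B-1}\geq\frac{3r}{8B}-1.
\]
Both $\langle p^kx\rangle$ and $\langle p^{k+r}x\rangle$ lie in $[0,p^{-l})$. Subtracting, we get $\|p^kMx\|<p^{-l}$. Since $p^kMx$ is nonzero of order $m(x)$, it follows that $m(x)>p^l$.
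\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
The assumption says that $(2r)^{B}\leq p^{r/(30B)}$. Since $r\geq p$, it also gives $r/B\geq30B\geq90$. Hence $m(x)>6$, by Lemma~\ref{lem:repulsion} at level $2$ and by definition at the higher levels.

By Lemmas~\ref{lem:count} and~\ref{lem:repulsion}, the pairs of level $2$ contribute at most
\[
(2r)^{4B}\,p^{\frac12-\frac{3r}{16B}}\leq p^{\frac12-\frac{13r}{240B}}\leq p^{-4}\leq\frac1{16}.
\]
For $t\geq3$ we have $(t-2)/2\geq t/6$, so the pairs of level $t$ contribute at most
\[
(2r)^{2tB}\,p^{-(t-2)r/2}\leq\big(p^{\frac r{45}-\frac r6}\big)^t\leq p^{-tr/7}.
\]
The sum of these bounds over $t\geq3$ is less than $1/16$. This completes the proof.
\end{proof}

\end{document}
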